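# Purity in the derived McKay correspondence: noncommutative threefolds and Hilbert schemes of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Cautis–Logvinenko purity theorem in two directions. In dimension three we prove it for noncommutative crepant resolutions, as conjectured by Craw. In every even dimension we prove it for the symmetric group acting on $\mathbb C^{2n}$: each irreducible representation corresponds to a Cohen–Macaulay sheaf on $\operatorname{Hilb}^n(\mathbb C^2)$, whose dimension and cohomological degree are read off from the Young diagram. We also prove vanishing theorems for these sheaves.

## 1. Introduction

We work over $\mathbb C$. A complex is *pure* if it is a shift of a coherent sheaf.

### Previous results

Let $G\subset \mathrm{SL}_3(\mathbb C)$ be finite. Let $\Psi:D^b_G(\mathbb C^3)\to D^b(G\text{-Hilb})$ be the inverse of the Bridgeland–King–Reid equivalence [BKR].

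Cautis and Logvinenko [CL] proved that $\Psi(\mathcal O_0\otimes\rho)$ is pure for irreducible $\rho$ when $G$ is abelian and $\mathbb C^3/G$ has an isolated singularity. For nontrivial $\rho$, this was extended to all abelian groups in [CCL] and to dimer models in [BCQ]. The trivial representation has to be excluded in general.

The strongest previous result is due to Craw, Lin and Yamagishi [CLY]. For every finite $G\subset\mathrm{SL}_3(\mathbb C)$ and every nontrivial $\rho$, they show that $\Psi(\mathcal O_0\otimes\rho)$ is either $\mathcal O_{\mathbb P^1}(-1)$ or a sheaf supported on a surface, placed in degree $0$ or $-1$. Craw [Cr] conjectured purity for three-dimensional noncommutative crepant resolutions (NCCRs) in general. That case is explicitly left aside in [CLY].

In higher dimensions, the basic example of the derived McKay correspondence is $\mathfrak S_n\subset\mathrm{SL}_{2n}(\mathbb C)$. Haiman [H1, H2] showed that the $\mathfrak S_n$-Hilbert scheme is $H_n=\operatorname{Hilb}^n(\mathbb C^2)$ and that the equivalence of [BKR] holds. He identified the image of the sign representation, which by duality gives that of the trivial one. For general representations I know only of numerical evidence for purity. Namely, $\nabla^m s_\lambda$ is Schur positive up to sign, as conjectured in [BGHT] and proved combinatorially in [BHMPS].

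### New results

**Theorem A.** Let $X$ be a normal Gorenstein affine threefold and $\pi:Y\to X$ a projective crepant resolution. Let $T$ be a globally generated tilting bundle with a summand $\mathcal O_Y$, and let $e_0\in A=\operatorname{End}(T)$ be the projection onto that summand. Let $\Psi$ be the inverse of
$$\Phi=R\Gamma(T\otimes-):D^b(Y)\to D^b(A).$$
If $S$ is a simple $A$-module with $e_0S=0$, then exactly one of the following holds.

- $(+)$ $\Psi(S)$ is a Cohen–Macaulay sheaf of dimension two.
- $(0)$ $\Psi(S)\cong\mathcal O_\ell(-1)$ for a curve $\ell\cong\mathbb P^1$.
- $(-)$ $\Psi(S)[-1]$ is a Cohen–Macaulay sheaf of dimension two.

Case $(-)$ holds if and only if $S$ is not a submodule of any fibre of $T$.

By [VdB, Theorem 6.3.1], every NCCR of $X$ of the form $\operatorname{End}(\mathcal O_X\oplus M')$ gives such a pair $(Y,T)$, with $Y$ parametrising modules generated at the vertex $0$. So Theorem A proves the purity conjecture of [Cr] for complex threefolds of finite type. Taking $A=\mathbb C[x,y,z]\rtimes G$ recovers the purity theorem of [CLY].

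For a partition $\lambda$ of $n$, let $V_\lambda$ be the irreducible representation of $\mathfrak S_n$, with $V_{(n)}$ trivial. Let
$$a(\lambda),\qquad d(\lambda),\qquad b(\lambda)$$
be the numbers of boxes $(i,j)$ of $\lambda$, in row $i$ and column $j$, with $i<j$, $i=j$ and $i>j$ respectively. Thus $a+d+b=n$, and the conjugate partition satisfies $a(\lambda')=b(\lambda)$.

Let $\mathfrak m=(x,y)\subset\mathbb C[x,y]$. Let $Z_n\subset H_n$ parametrise subschemes supported at the origin. Write $B$ for the tautological bundle, $\mathcal O(1)=\det B$, and $P$ for the Procesi bundle. In this setting $\Psi$ denotes the inverse of $\Phi=R\Gamma(P\otimes-)$.

**Theorem B.** For every partition $\lambda$ of $n\geq1$,
$$\Psi(\mathcal O_0\otimes V_\lambda)\cong\mathcal F_\lambda[a(\lambda)],$$
where $\mathcal F_\lambda$ is a Cohen–Macaulay sheaf of dimension $n-d(\lambda)$. Its support is contained in $\{I\in Z_n:I\subset\mathfrak m^{d(\lambda)}\}$, and
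$$\mathcal Ext^{\,n+d(\lambda)}(\mathcal F_\lambda,\mathcal O)\cong\mathcal F_{\lambda'}(1).$$

**Theorem C.** For all $i>0$, $l\ge0$ and $m\ge1$:

1. $H^i(H_n,\mathcal F_\lambda(1)\otimes B^{\otimes l})=0$;
2. $H^i(H_n,\mathcal F_\lambda(m)\otimes P)=0$;
3. $H^i(H_n,P^\vee\otimes B^{\otimes l})=0$.

Part (3) strengthens Haiman's vanishing theorem for $P\otimes B^{\otimes l}$ [H2], in a form that he conjectured.

Let $\Delta_g$ be the operator of [BGHT] that multiplies the modified Macdonald polynomial $\tilde H_\mu$ by $g[\sum_{(i,j)\in\mu}t^{i-1}q^{j-1}]$. In degree $n$ we have $\nabla=\Delta_{e_n}$.

**Corollary D.**

1. For $m\geq1$, the bigraded $\mathfrak S_n$-module $H^0(P\otimes\mathcal F_\lambda(m))$ has Frobenius series $(-1)^{a(\lambda)}\nabla^ms_\lambda$.
2. Let $J$ be the ideal of the big diagonal in $(\mathbb C^2)^n$. Then $V_\lambda$ occurs in $\operatorname{Tor}_i(J,\mathbb C)$ only for $i=a(\lambda)$.
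3. $\Delta_{s_\nu}e_n$ is Schur positive for every partition $\nu$.

### Method

Theorem A rests on a simple observation: if some nonzero sheaf is built from shifts of $\Psi(S)$, then $\Psi(S)$ is pure.

For Theorems B and C we use the Fitting ideal of $\mathbb C[x,y]/(I+I')$ on $H_n\times H_l$ as a Fourier–Mukai kernel. Its symmetry lifts Macdonald–Koornwinder duality to derived categories. Its resolution in §7 lifts an identity of Garsia, Haiman and Tesler [GHT]. The corresponding operator on K-theory was studied by Carlsson, Nekrasov and Okounkov [CNO]. The idea of pulling back exterior tensor powers of sheaves on a plane curve to the isospectral Hilbert scheme comes from Arinkin [Ar].

## 2. An acyclicity lemma

We write $D^{\le c}$ for the complexes with no cohomology above degree $c$. Tensor products and restrictions of complexes are derived. A perfect complex $N$ has *Tor-amplitude in $[u,v]$* at a point $w$ if $N\otimes k(w)$ has cohomology only in those degrees. Equivalently, $N_w$ is represented by finite free modules in those degrees.

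**Lemma 2.1.** Let $N$ be a perfect complex on a Cohen–Macaulay scheme of finite type. Suppose that at each point $w\in\operatorname{Supp}N$, closed or not, $N$ has Tor-amplitude in $[-k_w,0]$ with $k_w\le\dim\mathcal O_w$. Then $N$ is a sheaf, and $\operatorname{depth}N_w\ge\dim\mathcal O_w-k_w$.

*Proof.* At a generic point of the support of $\bigoplus_{i<0}\mathcal H^i(N)$, these modules have finite length. The acyclicity lemma of Peskine and Szpiro [PS] shows that they vanish, so that support is empty. The depth bound is the Auslander–Buchsbaum formula. ∎

## 3. Proof of Theorem A

The module $S$ is supported at a closed point $x\in X$, so $E=\Psi(S)$ is supported on $\pi^{-1}(x)$.

### Step 1: Tor-amplitude

This step follows [BCQ, CLY]. For a closed point $y\in Y$, write $T(y)=\Phi(\mathcal O_y)$ for the fibre. The equivalence and Serre duality give
$$H^{-i}(E\otimes k(y))^*\cong\operatorname{Ext}^i_A(S,T(y))\cong\operatorname{Ext}^{3-i}_A(T(y),S)^*.$$
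Since $T(y)$ is a quotient of $\Gamma(T)=Ae_0$, we have $\operatorname{Hom}(T(y),S)=0$. Hence $E$ has Tor-amplitude in $[-2,0]$.

If $S$ embeds in no $T(y)$, the amplitude is in $[-2,-1]$, and Lemma 2.1 gives case $(-)$. From now on assume that $S\subset T(y_0)$ for some $y_0$. We must prove $(0)$ or $(+)$.

### Step 2: isolating $S$

The hypotheses are preserved, and the conclusion can be checked, on a connected affine étale neighbourhood of $x$ with one point over $x$. Idempotents lift in finite algebras over a Henselian local ring. So we may assume that $A$ contains an idempotent $\epsilon$, orthogonal to $e_0$, which acts as $1$ on $S$ and as $0$ on the other simple modules supported at $x$.

Put $e=1-\epsilon$. Then $S$ is the only simple module supported at $x$ that is killed by $e$.

Call $N\in D^b(A)$ an *$S$-complex* if it is nonzero and its cohomology has finite length with all composition factors $S$. The *extreme degrees* of a nonzero bounded complex are the lowest and highest degrees in which it has cohomology.

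**Lemma 3.1.** Let $N$ be an $S$-complex with extreme degrees $u\le v$. Let $F$ be a triangulated functor from $D^b(A)$ to a bounded derived category, and suppose $F(S)$ has extreme degrees $p\le q$. Then $F(N)$ has extreme degrees $p+u$ and $q+v$.

*Proof.* First let $N$ be a module, and induct on its length. An exact sequence $0\to N'\to N\to S\to0$ shows that $F(N)$ has cohomology in $[p,q]$. It also shows that $H^pF(N')$ injects into $H^pF(N)$ and that $H^qF(N)$ surjects onto $H^qF(S)$. The general case follows from the truncation triangles of $N$. ∎

Applying this with $F=\Psi$ gives the following statement.

> $(*)$ If $\mathcal G$ is a sheaf and $\Phi(\mathcal G)$ is an $S$-complex, then $\Phi(\mathcal G)$ is a shifted module, $E$ is a shift of a sheaf $E'$, and $\mathcal G$ is an iterated extension of copies of $E'$.

We construct such a sheaf using the globally generated line bundle $L=\det(eT)$.

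### Step 3: $L$ has degree zero on an integral curve $\ell\subset\pi^{-1}(x)$

The bundle $eT|_\ell$ is globally generated of degree zero, so it is trivial. Let $\mathcal G$ be any line bundle on $\ell$ with $H^0(\mathcal G)=H^1(\mathcal G)=0$. These bundles form a nonempty open subset of $\operatorname{Pic}^{g-1}(\ell)$, which has dimension $g=p_a(\ell)$.

We have $e\Phi(\mathcal G)=R\Gamma(eT\otimes\mathcal G)=0$, so $(*)$ applies. Since $\mathcal G$ has length one at the generic point of $\ell$, we get $E'\cong\mathcal G$. This sheaf has projective dimension two, so Step 1 forces $E\cong\mathcal G$.

This holds for every choice of $\mathcal G$, so $g=0$. Thus $\ell\cong\mathbb P^1$ and $E\cong\mathcal O_\ell(-1)$.

### Step 4: there is no such curve

Now $L$ is ample on $\pi^{-1}(x)$. Shrink $X$ so that $L$ is ample and all other fibres of $\pi$ have dimension at most one.

*We claim that every finitely generated module killed by $e$ is supported at $x$.* Otherwise some simple module $S'$, supported at a different point, is killed by $e$. Then $R\Gamma(eT\otimes\Psi(S'))=0$. The support of $\Psi(S')$ has dimension at most one, so the hypercohomology spectral sequence degenerates. A nonzero cohomology sheaf $\mathcal H$ of $\Psi(S')$ therefore satisfies $R\Gamma(eT\otimes\mathcal H)=0$. In particular $\chi(\mathcal H)=0$, and Riemann–Roch gives
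$$c_1(L)\cdot[\mathcal H]=\chi(eT\otimes\mathcal H)-\operatorname{rk}(eT)\,\chi(\mathcal H)=0.$$
Ampleness forces $\mathcal H$ to have finite length, which contradicts $\chi(\mathcal H)=0$. This proves the claim.

Put $M=\Gamma(T)=Ae_0$. By Grothendieck duality and crepancy, $A$ is a maximal Cohen–Macaulay $\mathcal O_X$-module. Hence $M$ is reflexive and $A=\operatorname{End}_X(M)$. As $Y$ is smooth, $A$ has finite global dimension. Thus $A$ is an NCCR.

Let $(1,r_1,r_2)$ be the ranks of the summands of $M$ defined by $e_0$, $e-e_0$ and $\epsilon$. Put $c=r_2+1$ and consider the stability parameter
$$\theta=(r_2-cr_1,\ c,\ -1).$$
On a nonzero vector $(0,u_1,u_2)$ with $0\le u_i\le r_i$, it is positive if $u_1>0$ and negative otherwise. So $\theta$ is generic. We use the convention that $\theta$ is positive on nonzero proper submodules of a stable module. A stable module $V$ of dimension vector $(1,r_1,r_2)$ then has two properties:

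- (i) $V$ has no nonzero submodule killed by $e$;
- (ii) $V/Ae_0V$ is killed by $e$.

By [VdB, Theorem 6.3.1], the component $Y^+$ of the moduli space of stable modules that dominates $X$ is a projective crepant resolution. Moreover, its universal bundle $T^+$ is tilting, with endomorphism algebra $A$. Normalise it by $e_0T^+=\mathcal O$. Then $\Gamma(T^+)=M$, and by (ii) the bundle $eT^+$ is generated by $eM$.

The bundles $eT$ and $eT^+$ define maps from $Y$ and $Y^+$ to the Grassmann scheme over $X$ of rank $1+r_1$ quotients of $eM$. These maps agree generically, so they are birational onto the same image. Since $L$ is ample, $Y$ is the normalisation of that image. We obtain a morphism $Y^+\to Y$, which is an isomorphism because both are crepant resolutions.

Under this identification $eT=eT^+$. Since $T$ is generated by $M$, there is an $A$-linear inclusion $T\subset T^+$ inside their common generic fibre. It is strict, because $S\subset T(y_0)$ whereas $T^+(y_0)$ satisfies (i). Define
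$$\mathcal G=\operatorname{coker}\big((T^+)^\vee\to T^\vee\big)\neq0.$$
Then $e\Phi(\mathcal G)$ is the cone of
$$R\operatorname{Hom}(T^+,eT^+)\to R\operatorname{Hom}(T,eT),$$
and this map is the identity of $eA$. By the claim, $\Phi(\mathcal G)$ is an $S$-complex. By $(*)$, it lies in a single degree $u$.

Wherever $\mathcal G\otimes^Lk(y)$ is nonzero, its extreme degrees are $-1$ and $0$. Apply Lemma 3.1 to $F=\Psi(-)\otimes k(y)$. For every closed $y\in\operatorname{Supp}E$, it shows that $E\otimes k(y)$ has extreme degrees $-1-u$ and $-u$. Taking $y=y_0$ gives $u=0$. Lemma 2.1 now gives case $(+)$. ∎

## 4. Preliminaries on Hilbert schemes

Put $R=\mathbb C[x,y]$ and $R_n=R^{\otimes n}$. Let $X_n$ be the reduced fibre product of $H_n$ and $(\mathbb C^2)^n$ over $\operatorname{Sym}^n\mathbb C^2$. Let $\rho:X_n\to H_n$ be the projection and $P=P_n=\rho_*\mathcal O_{X_n}$. We write $B_n$ for $B$ when $n$ varies.

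The variety $H_n$ is smooth of dimension $2n$ and projective over $\operatorname{Sym}^n\mathbb C^2$, and $\mathcal O(1)$ is ample. We use the following theorems of Haiman [H1, H2].

- $X_n$ is Cohen–Macaulay. The sheaf $P$ is a locally free quotient of $\mathcal O\otimes R_n$, whose fibres are regular representations.
- The sign part of $P$ is $\mathcal O(1)$. Multiplication followed by projection to the sign part is a perfect pairing. So, compatibly with $R_n\rtimes\mathfrak S_n$,
$$P^\vee\cong P(-1)\otimes\mathrm{sgn}.\tag{1}$$
- $\Phi$ is an equivalence with inverse $\Psi=(P^\vee\otimes^L_{R_n}-)^{\mathfrak S_n}$, and
$$R\Gamma(P\otimes P^\vee)=R_n\rtimes\mathfrak S_n.\tag{2}$$

Define a perfect complex, supported on $Z_n$, by
$$E_\lambda=\operatorname{Hom}_{\mathfrak S_n}(V_\lambda,\ P\otimes^L_{R_n}\mathbb C).$$
Equation (1) and the self-duality of the Koszul complex give
$$\Psi(\mathcal O_0\otimes V_\lambda)\cong E_{\lambda'}(-1),\qquad E_\lambda^\vee\cong E_{\lambda'}(-1)[-2n].\tag{3}$$

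For $0\le j\le n$, let $P_{n,j}=P_n^{\mathfrak S_{n-j}}$, where $\mathfrak S_{n-j}$ permutes the last $n-j$ points. This bundle carries an action of $R_j\rtimes\mathfrak S_j$.

**Lemma 4.1.** The map $\mathcal O\otimes R_j\to P_{n,j}$ is surjective, and it induces an isomorphism $\Lambda^jB_n\cong P_{n,j}^{\mathrm{sgn}}$.

*Proof.* By Weyl's theorem, the invariants of $R_{n-j}$ are generated by the power sums $\sum_{i>j}x_i^ry_i^s$. Each of these is a function on $H_n$ minus an element of $R_j$. This proves surjectivity.

The map factors through $B_n^{\otimes j}$, since it does so generically and its target is torsion-free. Taking sign parts gives a surjection between bundles of the same rank $\binom nj$. ∎

For an ideal $I\subset R$ of finite colength, put $\mu(I)=\dim I/\mathfrak mI$. This depends only on the part of the subscheme at the origin. Both estimates in the next lemma are known; for the first see [BCJ].

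**Lemma 4.2.**

1. $\dim\{I\in Z_l:\mu(I)=s\}\le l-\binom s2$.
2. $\dim\{I\in Z_n:I\subset\mathfrak m^d\}\le n-d$.

*Proof.* (1) Induct on $l$. For $l=0$ we have $I=R$ and $s=1$. For $l>0$, the socle of $R/I$ has dimension $r=s-1\ge1$, by the Hilbert–Burch theorem. The ideal $I$ is determined by $I'=(I:\mathfrak m)\in Z_{l-r}$ and an $r$-dimensional quotient of $I'/\mathfrak mI'$. If $\mu(I')=r+u$, these data vary in dimension at most
$$l-r-\binom{r+u}2+ru=l-\binom{r+1}2-\binom u2.$$

(2) By [ES], a suitable one-parameter subgroup of the coordinate torus decomposes $Z_n$ into cells, each consisting of the points with a given monomial limit $I_0$. For one fixed coordinate, say $y$, the cell of $I_0$ has dimension $n-\min\{k:y^k\in I_0\}$. Our locus is closed and torus-invariant, so it meets only cells with $I_0\subset\mathfrak m^d$. ∎

In particular $\dim Z_l\le l-1$ for $l\ge1$. So subschemes of length $k$ with a given support of $t$ points vary in dimension at most $k-t$.

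For $\xi\in H_n$ and $\eta\in H_l$, let $n'$ and $l'$ be the lengths of their parts supported on $\operatorname{Supp}\xi\cap\operatorname{Supp}\eta$. Counting parameters for the supports gives three estimates.

- **(D1)** For fixed $\eta$, the $\xi$ with a given $n'\ge1$ have codimension at least $n'+1$ in $H_n$.
- **(D2)** The $\xi$ supported on a fixed curve have codimension at least $n$. Those that also meet a fixed $\eta$ have codimension at least $n+1$.
- **(D3)** The pairs $(\xi,\eta)$ with given $n',l'$ have codimension at least $n'+l'$ in $H_n\times H_l$.

## 5. A symmetric kernel

Let $f\in R$ be zero or nonconstant, and put $\Sigma=\operatorname{Spec}R/(f)$. So $\Sigma$ is the plane or a curve, possibly nonreduced. Its Hilbert scheme $\Sigma^{[l]}\subset H_l$ is the zero scheme of the section $f$ of $B_l$. If $f\ne0$, then (D2) shows that it is a local complete intersection of dimension $l$. In both cases it is Cohen–Macaulay and equidimensional.

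Let
$$\mathcal I_l=\ker\big(\mathcal O_{\Sigma^{[l]}}\otimes R/(f)\to B_l|_{\Sigma^{[l]}}\big).$$
This is a flat quasi-coherent sheaf on $\Sigma^{[l]}$ with an action of $R$. Its tensor power $\mathcal I_l^{\otimes n}$, taken over $\mathcal O_{\Sigma^{[l]}}$, has an action of $R_n\rtimes\mathfrak S_n$.

We may also regard $\mathcal I_l$ as a coherent sheaf on $\Sigma^{[l]}\times\mathbb C^2$. There it is perfect of Tor-amplitude in $[-1,0]$. Indeed, it is flat over $\Sigma^{[l]}$, and its fibres are $R$-modules with no nonzero submodule of finite length.

On $W=\Sigma^{[n]}\times\Sigma^{[l]}$, with projections $p_1$ and $p_2$, define
$$Q=B_n\boxtimes_RB_l,\qquad K=\operatorname{Fitt}_0(Q)\subset\mathcal O_W.$$
Here $\boxtimes_R$ means the tensor product of the pullbacks over $\mathcal O\otimes R$. Thus $Q$ is a finite $\mathcal O_W$-algebra with fibre $R/(I+I')$ at $(I,I')$. The definition of $K$ is symmetric in the two factors.

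We will use one piece of linear algebra twice. Suppose two $\mathfrak S_j$-equivariant quotient algebras of $\mathcal O\otimes R_j$ have sign parts
$$\Lambda^j\big((\mathcal O\otimes R)/\mathcal J\big)\quad\text{and}\quad\Lambda^j\big((\mathcal O\otimes R)/\mathcal J'\big),$$
as quotients of $\Lambda^j(\mathcal O\otimes R)$. Their tensor product over $\mathcal O\otimes R_j$ is the quotient by the sum of the two kernels. Since taking sign parts is exact, its sign part is
$$\Lambda^j\big((\mathcal O\otimes R)/(\mathcal J+\mathcal J')\big).\tag{4}$$

**Proposition 5.1.** On $H_n\times\Sigma^{[l]}$ there is an isomorphism
$$K\cong\big(P_n^\vee\boxtimes^L_{R_n}\mathcal I_l^{\otimes n}\big)^{\mathfrak S_n}.$$

*Proof.* There are $n$ maps $X_n\times\Sigma^{[l]}\to\mathbb C^2\times\Sigma^{[l]}$, one for each marked point. Let $N$ be the derived tensor product of the $n$ derived pullbacks of $\mathcal I_l$. Then
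$$\rho_*N=P_n\boxtimes^L_{R_n}\mathcal I_l^{\otimes n}.$$
Let $U$ be the open set on which the two subschemes are disjoint, and let $w\in\operatorname{Supp}N$.

If $f=0$, all but $n'$ of the factors are invertible at $w$. So the Tor-amplitude is in $[-n',0]$. By (D1), $\dim\mathcal O_w\ge n'+1$ when $w\notin U$.

If $f\ne0$, the Tor-amplitude is in $[-n,0]$, and all $n$ marked points lie on $\Sigma$. By (D2), $\dim\mathcal O_w\ge n$, with strict inequality when $w\notin U$.

In both cases, Lemma 2.1 shows that $N$ is a sheaf with positive depth at all points outside $U$. So $\rho_*N$ has no nonzero sections supported outside $U$.

By Lemma 4.1 and (4), the inclusion $\mathcal I_l\subset\mathcal O\otimes R/(f)$ induces a map
$$(\rho_*N)^{\mathrm{sgn}}\longrightarrow\Lambda^n(B_n/fB_n)\boxtimes\mathcal O=\det B_n\otimes\mathcal O_W.$$
It is an isomorphism on $U$, so it is injective. Since $P_n$ is a quotient of $\mathcal O\otimes R_n$, its image is the image of $\Lambda^n\mathcal I_l\to\Lambda^nB_n$ on $W$. As $Q=\operatorname{coker}(\mathcal I_l\to B_n)$, this image is $K\otimes\det B_n$. Now apply (1). ∎

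For $f=0$, the proof also shows that
$$\operatorname{depth}K_w\ge\dim\mathcal O_w-n'\qquad(w\in W),\tag{5}$$
because $\rho$ is finite and flat.

For a complex $\mathcal U$, let $\mathbb S_\lambda(\mathcal U)=\operatorname{Hom}_{\mathfrak S_n}(V_\lambda,\mathcal U^{\otimes n})$, with the Koszul sign rule.

**Corollary 5.2.** We have
$$Rp_{1*}(K\otimes p_2^*P_l)\cong\mathcal I_n^{\otimes l},\qquad Rp_{2*}(K\otimes p_1^*E_\lambda)\cong\mathbb S_\lambda(\mathcal I_l\otimes^L_R\mathbb C).\tag{6}$$
Consequently,
$$R\Gamma\big(\Sigma^{[n]},E_\lambda\otimes\mathcal I_n^{\otimes l}\big)\cong R\Gamma\big(\Sigma^{[l]},P_l\otimes\mathbb S_\lambda(\mathcal I_l\otimes^L_R\mathbb C)\big).\tag{7}$$

*Proof.* Proposition 5.1 and (2) give $Rp_{2*}(K\otimes p_1^*P_n)\cong\mathcal I_l^{\otimes n}$, compatibly with $R_n\rtimes\mathfrak S_n$. Exchanging $n$ and $l$ gives the first formula of (6). Applying $\otimes^L_{R_n}\mathbb C$ and taking the multiplicity space of $V_\lambda$ gives the second. Both sides of (7) compute $R\Gamma(W,K\otimes(E_\lambda\boxtimes P_l))$. ∎

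## 6. Proof of Theorem B

Write $a,b,d$ for $a(\lambda),b(\lambda),d(\lambda)$.

**Lemma 6.1.** Let $E$ be a perfect complex on $\Sigma^{[n]}$ and $c\in\mathbb Z$. Suppose that $R\Gamma(E\otimes\mathcal I_n^{\otimes j})\in D^{\le c+j}$ for all $j\ge0$. Then $R\Gamma(E\otimes B^{\otimes l})\in D^{\le c}$ for all $l\ge0$, and $E\in D^{\le c}$.

*Proof.* The bundle $B$ is resolved by $[\mathcal I_n\to\mathcal O\otimes R/(f)]$. So $B^{\otimes l}$ has a finite resolution whose term in degree $-j$ is a direct sum of copies of $\mathcal I_n^{\otimes j}$. This gives the first assertion. The second follows because $\mathcal O(1)$ is ample and $\mathcal O(m)$ is a summand of $B^{\otimes mn}$. ∎

**Lemma 6.2.** Let $\mathcal U=\mathbb C^s\oplus\mathbb C^{s'}[1]$.

1. $\mathbb S_\lambda(\mathcal U)$ vanishes in degree $-i$ unless $i\ge b-\binom s2$.
2. If $s,s'<d$, then $\mathbb S_\lambda(\mathcal U)=0$.

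*Proof.* In terms of ordinary and skew Schur functors, the part in degree $-i$ is
$$\bigoplus_{\nu\subset\lambda,\ |\lambda/\nu|=i}S_\nu(\mathbb C^s)\otimes S_{\lambda'/\nu'}(\mathbb C^{s'}).$$
In a nonzero summand, $\nu$ has at most $s$ rows. So it has at most $\binom s2$ boxes below the diagonal, which gives (1).

If $s<d$, then $\lambda/\nu$ contains all of row $d$ of $\lambda$. So $\lambda'/\nu'$ has a column of length at least $d>s'$, which gives (2). ∎

**Proposition 6.3.** Let $f=0$. For every vector bundle $\mathcal G$ on $H_l$,
$$R\Gamma\big(W,K\otimes(E_\lambda\boxtimes\mathcal G)\big)\in D^{\le l-b}.$$

*Proof.* By (6), this complex is $R\Gamma(H_l,\mathcal G\otimes\mathcal S)$, where $\mathcal S=\mathbb S_\lambda(\mathcal I_l\otimes_R^L\mathbb C)$. The derived fibre of $\mathcal S$ at $I$ is $\mathbb S_\lambda(\mathbb C^s\oplus\mathbb C^{s-1}[1])$, with $s=\mu(I)$. By Lemma 6.2(1), the sheaf $\mathcal H^{-i}(\mathcal S)$ is supported where
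$$\binom{\mu(I)}2\ge b-i.$$

Each fibre of $H_l\to\operatorname{Sym}^l\mathbb C^2$ is, up to nilpotents, a product of punctual Hilbert schemes. By Lemma 4.2(1), it meets this locus in dimension at most $l-b+i$. The morphism is projective with affine target, so
$$H^j\big(H_l,\mathcal G\otimes\mathcal H^{-i}(\mathcal S)\big)=0\qquad\text{for }j-i>l-b.$$
The hypercohomology spectral sequence finishes the proof. ∎

Take $\mathcal G=P_l$. Then (6) and Lemma 6.1 give
$$R\Gamma(E_\lambda\otimes B^{\otimes l})\in D^{\le-b}\quad(l\ge0),\qquad E_\lambda\in D^{\le-b}.\tag{8}$$

**Proposition 6.4.** The support of $E_\lambda$ is contained in $\{I\in Z_n:I\subset\mathfrak m^d\}$.

*Proof.* Suppose $I\in Z_n$ contains a polynomial $f$ whose order $r$ at the origin is less than $d$. Let $\Sigma$ be the curve $f=0$.

Let $M\subset\mathcal O_{\Sigma,0}$ be an ideal of finite colength, and let $z$ be a general linear form. Then $z$ is a nonzerodivisor. Because $\mathcal O_{\Sigma,0}/M$ has finite length, the snake lemma gives
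$$\dim M/zM=\dim\mathcal O_{\Sigma,0}/(z)=r.$$
So $M\otimes^L_R\mathbb C$ is a two-term complex $[M/zM\to M/zM]$ whose terms have dimension less than $d$.

By Lemma 6.2(2), the right side of (7) vanishes for all $l$. Lemma 6.1, applied for every $c$, gives $E_\lambda|_{\Sigma^{[n]}}=0$. Since $I\in\Sigma^{[n]}$, the point $I$ is not in the support of $E_\lambda$. ∎

We can now finish the proof. By (3), and by (8) applied to $\lambda'$, we have $E_\lambda^\vee\in D^{\le2n-a}$. Together with (8), this shows that $E_\lambda$ has Tor-amplitude in
$$[a-2n,\,-b],$$
an interval of length $2n-a-b=n+d$. By Proposition 6.4 and Lemma 4.2(2), the support of $E_\lambda$ has codimension at least $n+d$.

Lemma 2.1 now shows that $E_\lambda[-b]$ is a sheaf of depth at least $n-d$ at every closed point of its support. It is nonzero because $\Psi$ is an equivalence. So it is Cohen–Macaulay of dimension $n-d$.

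Define $\mathcal F_{\lambda'}$ by
$$E_\lambda=\mathcal F_{\lambda'}(1)[b(\lambda)].\tag{9}$$
The two formulas in (3) become the two isomorphisms of Theorem B. ∎

## 7. Proof of Theorem C and Corollary D

Theorem C(1) is immediate from (8) and (9). For the other parts we resolve $K$. Throughout this section $f=0$, so $W=H_n\times H_l$.

**Lemma 7.1.** For $0\le j\le\min(n,l)$,
$$\Lambda^jQ\cong\big(P_{n,j}\boxtimes^L_{R_j}P_{l,j}\big)^{\mathrm{sgn}},$$
and this sheaf has projective dimension at most $2j$. Moreover, $Rp_{1*}(\Lambda^jQ\otimes p_2^*P_l^\vee)$ is a direct sum of copies of $P_{n,j}$, with exactly one copy if $j=l$.

*Proof.* The derived tensor product is a Koszul complex of vector bundles, of length $2j$. On its support $n',l'\ge j$, so by (D3) the support has codimension at least $2j$. By Lemma 2.1 the complex is a sheaf. Its sign part is $\Lambda^jQ$, by Lemma 4.1 and (4).

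By (2),
$$R\Gamma(P_{l,j}\otimes P_l^\vee)=(R_l\rtimes\mathfrak S_l)^{\mathfrak S_{l-j}}.$$
This is a free $R_j\rtimes\mathfrak S_j$-module, of rank one if $j=l$. Each free summand of rank one contributes $(P_{n,j}\otimes\mathbb C[\mathfrak S_j])^{\mathrm{sgn}}\cong P_{n,j}$ to the pushforward. ∎

**Proposition 7.2.** With differential $1\wedge-$, the sequence
$$0\to K\to\mathcal O_W\to Q\to\Lambda^2Q\to\cdots\to\Lambda^{\min(n,l)}Q\to0$$
is exact.

*Proof.* Since $K$ annihilates $Q$, there is a map $K\to\Lambda^\bullet Q$, where $\Lambda^jQ$ is placed in degree $j$. Suppose its cone $C$ is nonzero. Localise at a generic point $w$ of the support of $C$, and put $k=\dim Q\otimes k(w)$.

If $k\le1$, then $Q$ is generated by $1$. So $Q=\mathcal O_w/K$ and $C=0$. Hence $k\ge2$.

*Degrees at most $k-2$.* We have $k\le\min(n',l')$, and (D3) gives $\dim\mathcal O_w\ge n'+l'$. By (5), $\operatorname{depth}K\ge k$. By Lemma 7.1,
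$$\operatorname{depth}\Lambda^jQ\ge2k-2j\ge k-j\qquad(j\le k),$$
while $\Lambda^jQ=0$ for $j>k$. So the local cohomology at $w$ of both $K$ and $\Lambda^\bullet Q$ vanishes in degrees below $k$. Since $C$ has cohomology of finite length,
$$H^i(C)=H^i_w(C)=0\qquad(i\le k-2).$$

*Degrees $k-1$ and $k$.* It remains to show that $\Lambda^\bullet Q$ is exact in these two degrees. This means that the map
$$1\wedge-:\ \Lambda^{k-1}(Q/\mathcal O_w\cdot1)\to\Lambda^kQ$$
is bijective.

Choose module generators $u_1=1,u_2,\dots,u_k$ of $Q$, and consider all relations $\sum c_iu_i=0$. Let $\mathfrak a$ be the ideal generated by all their coefficients. Let $\mathfrak a'$ be generated by the coefficients with $i\ge2$. The map above is the projection $\mathcal O_w/\mathfrak a'\to\mathcal O_w/\mathfrak a$.

Multiply a relation by $u_2$, and expand the products $u_iu_2$ for $i\ge2$ in the generators. In the new relation, the coefficient of $u_2$ is congruent to $c_1$ modulo $\mathfrak a'$. That coefficient lies in $\mathfrak a'$, so $c_1\in\mathfrak a'$. Thus $\mathfrak a=\mathfrak a'$ and $C=0$, a contradiction. ∎

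*Proof of Theorem C(2).* We first show, by induction on $l=0,\dots,n$, that
$$R\Gamma(E_\lambda\otimes P_{n,l})\in D^{\le-b(\lambda)}.\tag{10}$$
Let $F=R\Gamma(W,-\otimes(E_\lambda\boxtimes P_l^\vee))$. Proposition 7.2 gives a triangle
$$\Lambda^{<l}Q[-1]\to\Lambda^lQ[-l]\to K,$$
where $\Lambda^{<l}Q$ is the complex formed by the terms of degree less than $l$.

By Proposition 6.3, $F(K)\in D^{\le l-b}$. By Lemma 7.1 and the induction hypothesis, $F(\Lambda^{<l}Q[-1])\in D^{\le l-b}$. So $F(\Lambda^lQ)\in D^{\le-b}$, and by Lemma 7.1 this is (10).

Now consider the functor $\mathsf D=\Phi\circ(-\otimes\mathcal O(1))\circ\Psi$ on equivariant complexes supported at the origin. Taking $l=n$ in (10) gives
$$\mathsf D(\mathcal O_0\otimes V_\lambda)=R\Gamma(P\otimes E_{\lambda'})\in D^{\le-a(\lambda)}\subset D^{\le0}.$$
The sheaves $\mathcal O_0\otimes V_\lambda$ are all the simple objects supported at the origin. Hence $\mathsf D$ preserves each $D^{\le c}$. For $m\ge1$ it follows that
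$$R\Gamma(P\otimes\mathcal F_\lambda(m))[a(\lambda)]=\mathsf D^m(\mathcal O_0\otimes V_\lambda)\in D^{\le-a(\lambda)},$$
which is the required vanishing. ∎

*Proof of Theorem C(3).* By (10),
$$R\Gamma(P\otimes P)\otimes^L_{R_n}\mathbb C=\bigoplus_\lambda V_\lambda\otimes R\Gamma(E_\lambda\otimes P)\in D^{\le0}.$$
The graded Nakayama lemma gives $H^{>0}(H_n,P\otimes P)=0$ for every $n$. (This intermediate vanishing is known; see [BL].)

By (6),
$$R\Gamma(H_n,P_n^\vee\otimes\mathcal I_n^{\otimes l})=R\Gamma\big(W,K\otimes(P_n^\vee\boxtimes P_l)\big).$$
Replace $K$ by $\Lambda^\bullet Q$, and apply Lemma 7.1 with the two factors exchanged. The term $\Lambda^jQ[-j]$ contributes copies of $R\Gamma(H_l,P_{l,j}\otimes P_l)[-j]$. Since $P_{l,j}$ is a summand of $P_l$, this contribution lies in degree $j\le l$. Lemma 6.1 with $E=P^\vee$ and $c=0$ finishes the proof. ∎

*Proof of Corollary D.* The functors $\Phi$ and $\Psi$ are equivariant for the coordinate torus. We use three further facts from [H1, H2].

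- Under $\Phi$, tensoring with $S_\nu B$ acts on Frobenius series as $\Delta_{s_\nu}$.
- $\Phi(\mathcal O(1))=J\otimes\mathrm{sgn}$, and $\Phi(\mathcal O_{Z_n}(-1))$ has Frobenius series $e_n$.
- $\mathcal O_{Z_n}$ has a finite left resolution by direct sums of summands of tensor powers of $B$.

Part (1) follows from the first fact, Theorem B and Theorem C(2).

For part (2), the multiplicity space of $V_\lambda$ in $\operatorname{Tor}_i^{R_n}(J,\mathbb C)$ is
$$H^{-i}R\Gamma(E_{\lambda'}(1))=H^{a(\lambda)-i}(H_n,\mathcal F_\lambda(2)).$$
By Theorem C(1), it vanishes unless $i=a(\lambda)$.

For part (3), the third fact, equation (1) and Theorem C(3) show that $P\otimes S_\nu B\otimes\mathcal O_{Z_n}(-1)$ has no higher cohomology. So $\Delta_{s_\nu}e_n$ is the Frobenius series of its space of sections. ∎
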